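# The 8π dichotomy for the planar Patlak–Keller–Segel–Navier–Stokes system

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the Patlak–Keller–Segel system on $\mathbb R^2$, coupled to the Navier–Stokes equations through the force $n\nabla c$. We prove that every solution with mass larger than $8\pi$ blows up in finite time. The initial density is only assumed to be nonnegative and integrable, and the initial velocity is any divergence-free field in $L^2$. Thus a solution is global if and only if its mass is at most $8\pi$. For data with finite entropy and logarithmic moment, we bound the lifespan explicitly.

## 1. Introduction

We study the system introduced by Gong and He [GH]:
$$
\begin{cases}
\partial_t n+u\cdot\nabla n=\Delta n-\nabla\cdot(n\nabla c),\qquad \nabla c=-\dfrac1{2\pi}\dfrac{x}{|x|^2}*n,\\[1mm]
\partial_t u+u\cdot\nabla u+\nabla P=\Delta u+n\nabla c,\qquad \nabla\cdot u=0
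\end{cases}\tag{1.1}
$$
on $\mathbb R^2$. The initial data satisfy
$$
0\le n_0\in L^1,\qquad M:=\int n_0>0,\qquad u_0\in L^2,\qquad \nabla\cdot u_0=0. \tag{1.2}
$$
Let $T^*$ be the maximal existence time of the mild solution.

### Previous results

Without the fluid, the critical mass is $8\pi$ [BDP]. Wei [Wei] proved that a fluid-free solution with nonnegative $L^1$ data is global if and only if $M\le8\pi$. For the coupled system the following is known.

* Gong and He [GH] proved global existence for $M<8\pi$, for regular data with finite second moment.
* Lai, Wei and Zhou [LWZ, Theorem 1.3] proved global existence for $M\le 8\pi$, assuming $u_0\in H^1$ and
$$
n_0\log n_0\in L^1,\qquad n_0\log(1+|x|)\in L^1. \tag{1.3}
$$
* Wang, Wei and Zhang [WWZ] used rearrangements to prove global existence for $M\le8\pi$, $n_0\in L^1\cap L^\infty$ and $u_0\in H^1$, without (1.3). They also treat forces $n\nabla\phi$ with $\nabla\phi$ bounded. Since mild solutions are smooth at positive times, this settles the range $M\le8\pi$.

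For $M>8\pi$, blow-up for (1.1) was, to my knowledge, known only where the system decouples, as it does for radial solutions. The general question is raised in the introduction of [LWZ]. The obstacle is the last term of the virial identity
$$
\frac d{dt}\int|x|^2n=4M-\frac{M^2}{2\pi}+2\int n\,u\cdot x ,
$$
which has no sign. In other settings, both prescribed flows [KX, BH] and actively coupled flows [HKY] do prevent blow-up at supercritical mass. The recent threshold theorem [DWZ] and the three-dimensional blow-up construction [LZ] concern different, buoyancy-driven systems.

### New results

**Theorem 1.** *Assume (1.2). If $M>8\pi$, then $T^*<\infty$ and $\limsup_{t\uparrow T^*}\int n\log^+n=\infty$. Consequently, $T^*=\infty$ if and only if $M\le8\pi$.*

No symmetry, moment, entropy, concentration or smallness condition is imposed. The new assertion is the blow-up. For completeness, Section 8 gives a short independent proof of the known global half.

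Put
$$
\kappa=\frac{M(M-8\pi)}{4\pi},\qquad F[n]=\int n\log n+\frac1{4\pi}\iint n(x)n(y)\log|x-y|\,dx\,dy .
$$

**Theorem 2.** *Assume (1.2), (1.3) and $M>8\pi$. Then*
$$
T^*\le \frac{\kappa M}{2}\exp\left(\frac{2F[n_0]+\|u_0\|_2^2+6M}{\kappa}\right).
$$

Both sides transform in the same way under the scaling of (1.1). The following inequality takes the place of the virial identity.

**Theorem 3.** *Let $0\le n\in W^{1,1}\cap L^\infty$ have mass $M>8\pi$, with $n\log(1+|x|)\in L^1$. Then*
$$
F[n]+\kappa\log\|\nabla n-n\nabla c\|_1\ge-3M .
$$

By Theorem 3, the dissipation is at least exponentially large in minus the energy, and this gives Theorem 2.

Without a logarithmic moment the free energy need not be defined, so we truncate it. The resulting error is the work done by distant mass. It is hard to estimate because $H^1\not\subset L^\infty$, so the fluid may carry a concentrated lump of cells very fast. Section 6 shows that such fast transport takes place only in multiples of $8\pi$, which is enough to control the error.

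Deducing blow-up from a lower bound for the dissipation in terms of the energy is a strategy used by Winkler [Wi] for radial solutions of the fully parabolic system. Symmetrized local virial identities and the role of $8\pi$ in local concentration are classical; see [SS]. Entropies modified at low density appear in [NO, LWZ]. Lemma 3.2 is a multiscale form of the logarithmic Hardy–Littlewood–Sobolev inequality [CL, Be], and we prove it directly.

Throughout, $C$ depends only on $M$ unless stated otherwise, and $\langle x\rangle=(1+|x|^2)^{1/2}$.

## 2. Local theory

By [LWZ, Theorem 3.2], data satisfying (1.2) generate a unique maximal mild solution $(n,u)\in C([0,T^*);L^1\times L^2)$. It conserves mass, and for $t>0$ it is classical with $n>0$. It is constructed by contraction for the Duhamel equations in the norm $\sup_t t^{1/4}(\|n\|_{4/3}+\|u\|_4)$. We use three standard consequences of this construction and of parabolic smoothing.

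* **(L1)** The existence time is bounded below in terms of $\|n_0\|_{4/3}+\|u_0\|_4$.
* **(L2)** Solutions depend continuously on the data, so $T^*$ is lower semicontinuous on $L^1\times L^2$.
* **(L3)** For every $k$, the solution is $C^1$ on $(0,T^*)$ with values in $(W^{k,1}\cap W^{k,\infty})\times H^k$. This holds up to $t=0$ if the data lie in all these spaces. We then call the solution *smooth*.

Every solution becomes smooth after a shift of the initial time. The system and the mass are invariant under the scaling
$$
n^L(x,t)=L^2n(Lx,L^2t),\qquad u^L(x,t)=Lu(Lx,L^2t). \tag{2.1}
$$

**Lemma 2.1.** *If $T^*<\infty$, then $\limsup_{t\uparrow T^*}\int n\log^+n=\infty$.*

*Proof.* Otherwise we may assume that the solution is smooth and that $\int n\log^+n\le S$ on $[0,T^*)$. We have
$$
\tfrac12\tfrac d{dt}\|n\|_2^2+\|\nabla n\|_2^2=\tfrac12\|n\|_3^3 .
$$
For $k>1$ let $f=(n-k)_+$. Then $n^3\le8f^3+4k^2n$ and $\|f\|_1\le S/\log k$. Also $\|f\|_3^3\le C\|f\|_1\|\nabla f\|_2^2$ by the Gagliardo–Nirenberg inequality. Taking $k$ large gives $n\in L^\infty_tL^2_x\cap L^2_tH^1_x$ on $[0,T^*)$.

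Since $\|\nabla c\|_4\le C\|n\|_{4/3}$, it follows that $n\nabla c\in L^2_{t,x}$. The energy and enstrophy estimates then give $u\in L^\infty_tH^1_x$. By (L1) the solution extends past $T^*$, a contradiction. ∎

We will also use the elementary inequality
$$
s\log^+\frac1{|z|}\le s\log^+s+\frac1{|z|}\log^+\frac1{|z|}\qquad(s\ge0), \tag{2.2}
$$
which follows by separating the cases $s\ge1/|z|$ and $s<1/|z|$.

Finally, let $G$ be the fundamental solution of $1-\Delta$. It is radial, positive and decays at infinity, and $0<-G'(r)\le1/(2\pi r)$. For $\mu\in L^1\cap L^\infty$ and $v\in H^1$,
$$
\Big|\int\mu\cdot v\Big|\le\|v\|_{H^1}\Big(\int\mu\cdot(G*\mu)\Big)^{1/2}. \tag{2.3}
$$

## 3. Two inequalities for densities

In this section $0\le n\in W^{1,1}\cap L^\infty$ has mass $M>0$. For $a\in\mathbb R^2$ and $r>0$ set
$$
j=\nabla n-n\nabla c,\qquad g_{a,r}(x)=\frac r{r+|x-a|},\qquad \xi_{a,r}(x)=\frac{x-a}{r+|x-a|},
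$$
$$
m(a,r)=\int_{B(a,r)}n,\qquad N(a,r)=\int n\,g_{a,r}(1-g_{a,r}),\qquad J=\sup_{a,r}\Big|\int j\cdot\xi_{a,r}\Big| .
$$
Clearly $J\le\|j\|_1$. Since $\int_0^\infty d\,(r+d)^{-2}dr=1$ for $d>0$,
$$
\int_0^\infty N(a,r)\frac{dr}r=M\qquad\text{for every }a. \tag{3.1}
$$

**Lemma 3.1.** *For all $a$ and $r$,*
$$
m(a,r)\le8\pi+4\sqrt{\pi rJ}+\tfrac12rJ, \tag{3.2}
$$
$$
\operatorname{dist}\big(m(a,r),\{0,8\pi\}\big)\le rJ+CN(a,r). \tag{3.3}
$$
*In particular, $J>0$ if $M>8\pi$.*

*Proof.* Translate so that $a=0$. Write $g=g_{0,r}$, $N=N(0,r)$, $A=\int ng$ and $X=r\xi_{0,r}=xg(x)$. Then $\operatorname{div}X=2g-g(1-g)$. Integration by parts and symmetrization give
$$
\int j\cdot X=-2A+N+\frac1{4\pi}\iint n(x)n(y)K(x,y),\qquad K(x,y)=\frac{(X(x)-X(y))\cdot(x-y)}{|x-y|^2}.
$$
We have
$$
X(x)-X(y)=g(y)(x-y)+(g(x)-g(y))x,\qquad |g(x)-g(y)|\le \frac{g(x)g(y)|x-y|}r .
$$
Since $g(x)|x|/r=1-g(x)$, this gives $|K-g(y)|\le g(y)(1-g(x))$. Equivalently,
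$$
0\le K(x,y)-g(x)g(y)\le2g(y)(1-g(x)).
$$
If $|x|\le|y|$, the right side is at most $2g(x)(1-g(x))$. As $K$ is symmetric, we obtain
$$
0\le\int j\cdot X-\frac{A(A-8\pi)}{4\pi}\le\Big(1+\frac M\pi\Big)N. \tag{3.4}
$$

The first inequality gives $A(A-8\pi)\le4\pi rJ$, and hence $A\le8\pi+rJ/2$. So for every $\rho>0$,
$$
m(0,\rho)\le(1+\rho/r)A\le8\pi+\frac{8\pi\rho}r+\frac{rJ}2+\frac{\rho J}2 .
$$
Taking the infimum over $r$ proves (3.2).

Inequality (3.3) follows from (3.4), together with $\operatorname{dist}(A,\{0,8\pi\})\le|A(A-8\pi)|/(4\pi)$ and $|A-m(0,r)|\le2N$. The last bound holds because $|g-1_{B(0,r)}|=\min(g,1-g)\le2g(1-g)$. ∎

Define the truncated free energy
$$
F_R[n]=\int n\log^+(R^2n)-\frac1{4\pi}\iint n(x)n(y)\log^+\frac R{|x-y|}.
$$
It is finite without any moment assumption.

**Lemma 3.2.** *If $M>8\pi$, then for every $R>0$,*
$$
F_R[n]\ge-\kappa\log^+(RJ)-3M. \tag{3.5}
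$$
*If $M\le8\pi$, then*
$$
F_1[n]\ge\frac1{8\pi}\int\big(8\pi-m(x,1)\big)\,n\log^+n\,dx-\frac{3M}8. \tag{3.6}
$$

*Proof.* Let $\rho(x)=n(x)^{-1/2}$. For each $r>0$ split $n=h_r+l_r$, where $h_r=n1_{\{\rho<r\}}$. Then $l_r\le r^{-2}$. Put $\lambda(x,r)=\int_{B(x,r)}l_r$. By symmetry,
$$
\iint_{|x-y|<r}n(x)n(y)=\iint_{|x-y|<r}l_r(x)l_r(y)+\int h_r(x)\big[m(x,r)+\lambda(x,r)\big]dx .
$$
The first term on the right is at most $\pi r^2\|l_r\|_2^2$, and
$$
\int_0^\infty\pi r^2\|l_r\|_2^2\,\frac{dr}r=\frac\pi2\int_{\{n>0\}} n^2\rho^2=\frac{\pi M}2 .
$$
Integrate the preceding identity against $dr/r$ on $(0,R)$ and use $\log^+(R^2n)=2\log^+(R/\rho)$. This gives
$$
-4\pi F_R[n]\le\frac{\pi M}2+\int_{\{\rho<R\}}n(x)\,I_x(\rho(x),R)\,dx, \tag{3.7}
$$
where
$$
I_x(\alpha,\beta)=\int_\alpha^\beta\big[m(x,r)+\lambda(x,r)-8\pi\big]\frac{dr}r .
$$

For $r>\alpha$, use $l_r\le r^{-2}$ inside $B(x,\sqrt{\alpha r})$ and $l_r\le n$ outside it. This yields
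$$
\lambda(x,r)\le m(x,r)-m(x,\sqrt{\alpha r})+\pi\alpha/r .
$$
A change of variables gives $\int_\alpha^\beta m(x,\sqrt{\alpha r})\frac{dr}r=2\int_\alpha^{\sqrt{\alpha\beta}}m(x,r)\frac{dr}r$. Therefore, for all $0<\alpha<\beta$,
$$
I_x(\alpha,\beta)\le\pi+2\int_{\sqrt{\alpha\beta}}^\beta\big(m(x,r)-8\pi\big)\frac{dr}r. \tag{3.8}
$$

If $M\le8\pi$ and $\rho(x)<1$, then (3.8) gives $I_x(\rho(x),1)\le\pi-\frac12(8\pi-m(x,1))\log n(x)$. Inserting this in (3.7) proves (3.6).

If $M>8\pi$, split the interval $(\rho(x),R)$ at $1/J$ and apply (3.8) to each nonempty part. By (3.2), the part below $1/J$ contributes at most
$$
\pi+2\int_0^{1/J}\Big(4\sqrt{\pi rJ}+\frac{rJ}2\Big)\frac{dr}r=\pi+16\sqrt\pi+1 .
$$
Since $m\le M$, the part above $1/J$ contributes at most $\pi+(M-8\pi)\log^+(RJ)$. Now (3.7) gives (3.5), because $\frac18+\frac{2\pi+16\sqrt\pi+1}{4\pi}<3$. ∎

**Proof of Theorem 3.** The logarithmic moment makes the negative part of $n\log n$ integrable [LWZ, Lemma 2.9]. By dominated convergence, as $R\to\infty$,
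$$
F_R[n]+\kappa\log R=\int n\max(\log n,-2\log R)+\frac1{4\pi}\iint n(x)n(y)\min(\log|x-y|,\log R)\longrightarrow F[n]. \tag{3.9}
$$
For $R\ge1/J$, the left side is at least $-\kappa\log J-3M$ by (3.5). Finally, $J\le\|j\|_1$. ∎

## 4. The truncated energy

For a smooth solution, write the density equation as
$$
\partial_tn+\operatorname{div}w=0,\qquad w=nu-j .
$$
Then $w\in C([0,T^*);W^{1,1})$. Define
$$
E_R=F_R[n]+\frac1{2R^2}\int\min(R^2n,1)^2+\frac12\|u\|_2^2,\qquad D_R=\int_{\{n>R^{-2}\}}\frac{|j|^2}n,\qquad \ell_R(z)=\log^+\frac{|z|}R .
$$
The middle term of $E_R$ lies between $0$ and $\frac12\int\min(n,R^{-2})$, so it tends to $0$ as $R\to\infty$. Under (2.1) we have $E_1[n^R_0,u^R_0]=E_R[n_0,u_0]$. From now on, $b=\min(n,1)$.

**Lemma 4.1.** *Every smooth solution satisfies*
$$
\frac d{dt}E_R+D_R+\|\nabla u\|_2^2\le\frac{3M}{2R^2}-\frac1{2\pi}\int w\cdot(\nabla\ell_R*n). \tag{4.1}
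$$

*Proof.* By scaling we may take $R=1$. The function $\beta(s)=s\log^+s+\frac12\min(s,1)^2$ is $C^{1,1}$, with $\beta''(s)=1/\max(s,1)$. Since $\operatorname{div}u=0$,
$$
\frac d{dt}\int\beta(n)=-\int\frac{j\cdot\nabla n}{\max(n,1)} .
$$
As $\log^+(1/|z|)=\ell_1(z)-\log|z|$, the interaction term of $F_1$ has time derivative
$$
-\int w\cdot\nabla c-\frac1{2\pi}\int w\cdot(\nabla\ell_1*n).
$$
Also $\frac d{dt}\frac12\|u\|_2^2=-\|\nabla u\|_2^2+\int nu\cdot\nabla c$. On adding, the terms $\int nu\cdot\nabla c$ cancel, and
$$
\frac d{dt}E_1+\|\nabla u\|_2^2+\int j\cdot\Big(\frac{\nabla n}{\max(n,1)}-\nabla c\Big)=-\frac1{2\pi}\int w\cdot(\nabla\ell_1*n).
$$
On $\{n>1\}$ the integrand on the left equals $|j|^2/n$. On $\{n\le1\}$ it is at least $-(1+n)\nabla n\cdot\nabla c$. The lemma follows, since
$$
\int_{\{n\le1\}}(1+n)\nabla n\cdot\nabla c=\int\nabla\big(b+\tfrac12b^2\big)\cdot\nabla c=\int\big(b+\tfrac12b^2\big)n\le\tfrac32M.\qquad∎
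$$

**Lemma 4.2.** *For every $y\in\mathbb R^2$ and every bounded Lipschitz vector field $\zeta$,*
$$
\int\frac{b(x)}{|x-y|}dx\le2\pi+M,\qquad \Big|\int j\cdot\zeta\Big|\le C\big(1+\sqrt{D_1}\big)\|\zeta\|_\infty+\int b\,|\operatorname{div}\zeta|. \tag{4.2}
$$
*Moreover,*
$$
J\le C\big(1+\sqrt{D_1}\big). \tag{4.3}
$$

*Proof.* For the first bound, split the integral at $|x-y|=1$. That bound implies $\int b|\nabla c|\le C$. Almost everywhere,
$$
j=j1_{\{n>1\}}+\nabla b-n1_{\{n\le1\}}\nabla c,
$$
and $\int_{\{n>1\}}|j|\le\sqrt{MD_1}$. Integrating the term $\nabla b$ by parts gives the second bound. Taking $\zeta=\xi_{a,r}$, for which $|\zeta|\le1$ and $|\operatorname{div}\zeta|\le2/|x-a|$, gives (4.3). ∎

## 5. Proof of Theorem 2

First suppose that the solution is smooth. Set
$$
\mathcal E_0=F[n_0]+\tfrac12\|u_0\|_2^2,\qquad D=\int\frac{|j|^2}n,\qquad y(t)=\int_0^tD .
$$
Fix $t<T^*$. Since $|\nabla\ell_R*n|\le M/R$ and $\int_0^t\|w\|_1<\infty$, integrating (4.1) gives
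$$
F_R[n(t)]+\int_0^tD_R\le E_R(0)+o(1)\qquad(R\to\infty).
$$
Add $\kappa\log R$ to both sides and let $R\to\infty$. We use (3.5) at time $t$, (3.9) at time $0$, and monotone convergence for $D_R$. The result is
$$
y(t)\le\mathcal E_0+3M+\kappa\log J(t)<\infty .
$$
By the Cauchy–Schwarz inequality, $J^2\le\|j\|_1^2\le MD$. Hence, for almost every $t$,
$$
y'\,e^{-2y/\kappa}\ge M^{-1}e^{-2(\mathcal E_0+3M)/\kappa}.
$$
The integral of the left side over $(0,T^*)$ is at most $\kappa/2$. This proves the stated bound.

Now let the data satisfy only (1.2) and (1.3). By (1.3) and (2.2), the function $n_0(x)n_0(y)\log|x-y|$ is integrable. Truncate $n_0$ to $n_01_{\{n_0\le k,\,|x|\le k\}}$ and mollify at a sufficiently small scale. Mollify $u_0$ as well. This produces smooth data that converge to $(n_0,u_0)$ in $L^1\times L^2$, and whose values of $M$ and $\mathcal E_0$ converge too. The bound passes to the limit by (L2). ∎

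## 6. Transport modulo 8π

We will measure the mass in superlevel sets of a function $\Phi$. A bounded random perturbation of $\Phi$ makes these sets separate points.

Fix $\varphi\in C_c^\infty(B(0,2))$ with $\varphi=1$ on $\overline{B(0,1)}$. Let $(\psi_i)$ enumerate the functions
$$
\varphi(x-k),\qquad (x_1-k_1)\varphi(x-k),\qquad (x_2-k_2)\varphi(x-k)\qquad(k\in\mathbb Z^2).
$$
Let $\omega_i$ be independent and uniformly distributed on $[-1,1]$, and put $\psi_\omega=\varepsilon_0\sum_i\omega_i\psi_i$. The supports have bounded overlap. So we can fix an absolute constant $\varepsilon_0>0$ such that $|\psi_\omega|,|\nabla\psi_\omega|,|\nabla^2\psi_\omega|\le1$ for all $\omega$. For a continuous function $\Phi$, write $\Phi_\omega=\Phi+\psi_\omega$.

**Lemma 6.1.** *For $x\ne y$ and $d>0$,*
$$
\mathbb P\big(|\Phi_\omega(x)-\Phi_\omega(y)|\le d\big)\le Cd\Big(1+\frac1{|x-y|}\Big), \tag{6.1}
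$$
*with an absolute constant $C$. Almost surely, every level set of $\Phi_\omega$ has Lebesgue measure zero.*

*Proof.* Choose $k\in\mathbb Z^2$ with $|x-k|\le1$. If $|y-k|>2$, then $\varphi(x-k)-\varphi(y-k)=1$. Otherwise use the identity
$$
x-y=\big[(x-k)\varphi(x-k)-(y-k)\varphi(y-k)\big]-(y-k)\big[\varphi(x-k)-\varphi(y-k)\big].
$$
In either case some $i$ satisfies $|\psi_i(x)-\psi_i(y)|\ge\frac14\min(|x-y|,1)$. Conditioning on all variables other than $\omega_i$ gives (6.1).

By (6.1) and Fubini's theorem, the set $\{(x,y):\Phi_\omega(x)=\Phi_\omega(y)\}$ is almost surely null in $\mathbb R^4$. This proves the last assertion. ∎

For a smooth solution define
$$
Y(t)=\int_0^t\big(1+D_1+\|u\|_{H^1}^2\big)^{3/4}dt' .
$$

**Proposition 6.2.** *Let $\Theta\in C^2(\mathbb R)$ be $8\pi$-periodic. Let $\Phi\in C^2(\mathbb R^2)$ satisfy $|\nabla\Phi|,|\nabla^2\Phi|\le\Lambda$, and let $\chi\in C^1_c(\mathbb R)$ satisfy $|\chi|,|\chi'|\le1$. For a smooth solution put*
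$$
\tau_t(s)=\int_{\{\Phi_\omega>s\}}n(x,t)\,dx,\qquad Z(t)=\mathbb E\int_{\mathbb R}\chi(s)\,\Theta(\tau_t(s))\,ds .
$$
*Then $|Z(t)-Z(0)|\le CY(t)$, where $C$ depends only on $M$, $\Lambda$ and $\Theta$. In particular, $C$ does not depend on the support of $\chi$.*

*Proof.* In this proof $C=C(M,\Lambda,\Theta)$, and we suppress $t$.

*Step 1: the derivative of $Z$.* By Lemma 6.1, $\tau$ is almost surely continuous. So $Q_\omega(\sigma)=\int_{-\infty}^\sigma\chi(s)\Theta'(\tau(s))\,ds$ is a bounded $C^1$ function with bounded derivative. Since $n\in C^1_tL^1_x$, Fubini's theorem gives
$$
Z'=\mathbb E\int\partial_tn\;Q_\omega(\Phi_\omega)=\int w\cdot\zeta=\int n\zeta\cdot u-\int j\cdot\zeta, \tag{6.2}
$$
where
$$
\zeta(x)=\mathbb E\big[\Theta'\big(\tau(\Phi_\omega(x))\big)V_\omega(x)\big],\qquad V_\omega=\chi(\Phi_\omega)\nabla\Phi_\omega .
$$
Note that $|V_\omega|+|\nabla V_\omega|+|\zeta|\le C$.

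*Step 2: the term containing $j$.* The difference $|\tau(\Phi_\omega(x))-\tau(\Phi_\omega(x'))|$ is at most the $n$-mass of the set
$$
\{y:|\Phi_\omega(y)-\Phi_\omega(x)|\le(\Lambda+1)|x-x'|\}.
$$
By (6.1),
$$
|\zeta(x)-\zeta(x')|\le C|x-x'|\Big(1+\int\frac{n(y)}{|x-y|}dy\Big).
$$
Since $n\in L^1\cap L^\infty$, the field $\zeta$ is Lipschitz. The first bound in (4.2) gives $\int b|\operatorname{div}\zeta|\le C$. The second then gives
$$
\Big|\int j\cdot\zeta\Big|\le C\big(1+\sqrt{D_1}\big). \tag{6.3}
$$

*Step 3: cancellation on balls.* Let $B=B(a,r)$ with $r\le1$, and let $m=m(a,r)$. Split $\tau=\tau_B+\tau_{B^c}$ according to the decomposition $n=n1_B+n1_{B^c}$. Put $\theta=\tau_{B^c}(\Phi_\omega(a))$, and let $e_\omega$ be the $n$-mass of the set
$$
\{y\notin B:|\Phi_\omega(y)-\Phi_\omega(a)|\le(\Lambda+1)r\}.
$$
For $x\in B$ we have $|\tau_{B^c}(\Phi_\omega(x))-\theta|\le e_\omega$ and $|V_\omega(x)-V_\omega(a)|\le Cr$. Hence
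$$
\int_Bn\,\Theta'(\tau(\Phi_\omega))V_\omega=V_\omega(a)\int_Bn\,\Theta'\big(\theta+\tau_B(\Phi_\omega)\big)+O(r+e_\omega).
$$
The image of $n1_B\,dx$ under $\Phi_\omega$ has no atoms, and $\tau_B$ is its tail function. So the image of $n1_B\,dx$ under $\tau_B\circ\Phi_\omega$ is Lebesgue measure on $[0,m]$. The integral on the right therefore equals
$$
\Theta(\theta+m)-\Theta(\theta).
$$
By periodicity, its absolute value is at most $C\operatorname{dist}(m,\{0,8\pi\})$.

For $y\notin B$ we have $r/|y-a|\le4g_{a,r}(y)(1-g_{a,r}(y))$. Thus (6.1) gives $\mathbb E\,e_\omega\le C(r+N(a,r))$. Using (3.3), we conclude that
$$
\Big|\int_{B(a,r)}n\zeta\Big|\le C\big(r(1+J)+N(a,r)\big). \tag{6.4}
$$

*Step 4: the term containing $u$.* For every $a$,
$$
G*(n\zeta)(a)=\int_0^\infty\Big(\int_{B(a,r)}n\zeta\Big)(-G'(r))\,dr .
$$
For $r\le1/(1+J)$ use (6.4) and (3.1). For larger $r$ use $\|n\zeta\|_1\le C$. This gives
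$$
\|G*(n\zeta)\|_\infty\le C\log(2+J).
$$
By (2.3) and (4.3),
$$
\Big|\int n\zeta\cdot u\Big|\le C\|u\|_{H^1}\sqrt{\log(2+J)}\le C\|u\|_{H^1}(1+D_1)^{1/4}.
$$
Together with (6.2) and (6.3), this gives $|Z'|\le CY'$ almost everywhere. ∎

## 7. Blow-up without moments

Fix $M>8\pi$, and let $\eta\in(0,2\pi]$ be determined by $M-4\eta\in8\pi\mathbb Z$.

Choose $\vartheta\in C_c^\infty((-2,2))$ with $0\le\vartheta\le1$ and $\vartheta=1$ on $[-1,1]$. Let $\Theta$ be the $8\pi$-periodic function equal to $\tau\vartheta(\tau/\eta)$ for $|\tau|\le4\pi$. It is smooth, and nonpositive on $[2\eta,8\pi]\supset[3\eta,4\eta]$. Hence
$$
\Theta(\tau)=\tau\ \text{ on }[0,\eta],\qquad \Theta(\tau)\le\tau\ \text{ for }\tau\ge0,\qquad \Theta\le0\ \text{ on }[M-\eta,M]. \tag{7.1}
$$

**Proposition 7.1.** *There is $c_*=c_*(M)>0$ with the following property. If a smooth solution of mass $M$ satisfies*
$$
\int_{|x|>1}n_0\le\eta,\qquad E_1(0)\le0,\qquad e^{E_1(0)/(2\kappa)}\le c_*\delta,\quad\text{where }\ \delta=\int_{|x|>5}n_0,
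$$
*then $T^*\le1$.*

*Proof.* Note that $0<\delta\le\eta$.

*Step 1: some mass stays near the origin.* Apply Proposition 6.2 with $\Phi=\langle x\rangle$ and a fixed nonzero $\chi\ge0$ supported in $(3,4)$. For $3<s<4$,
$$
\{|x|>5\}\subset\{\Phi_\omega>s\}\subset\{|x|>1\}.
$$
Thus $\delta\le\tau_0(s)\le\eta$, and $Z(0)\ge\delta\int\chi$.

If $\int_{B(0,5)}n(t)<\eta$, then $\tau_t(s)\in[M-\eta,M]$ for these $s$. In that case $Z(t)\le0$ by (7.1), and so $CY(t)\ge\delta\int\chi$. Hence there is $c_0=c_0(M)\in(0,1/\eta]$ such that
$$
Y(t)\le c_0\delta\quad\Longrightarrow\quad\int_{B(0,5)}n(t)\ge\eta. \tag{7.2}
$$
Let $I=\{t\in[0,T^*):Y(t)\le c_0\delta\}$. This is an interval containing $0$, and $t\le Y(t)\le1$ on $I$.

*Step 2: the long-range term.* We claim that
$$
\int_0^t\!\!\int w\cdot(\nabla\ell_1*n)\,dx\,dt'\ge-C\qquad(t\in I). \tag{7.3}
$$
Fix $t\in I$ and put $\nu=n(t)+n_0$. If $f$ is bounded, even and Lipschitz, the continuity equation gives
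$$
\begin{aligned}
2\int_0^t\!\!\int w(t')\cdot(\nabla f*n(t'))\,dx\,dt'&=\iint f(x-y)\big[n(x,t)n(y,t)-n_0(x)n_0(y)\big]\\
&=\int(n(t)-n_0)\,(f*\nu)=\int_0^t\!\!\int w(t')\cdot(\nabla f*\nu)\,dx\,dt' .
\end{aligned}
$$
Let $h(z)=\log\langle z\rangle$. For the bounded function $f=\ell_1-h$, these expressions are bounded in absolute value by $C$. For $f=\min(h,k)$, we let $k\to\infty$ in the first and last expressions by dominated convergence. Adding the two results gives
$$
2\int_0^t\!\!\int w\cdot(\nabla\ell_1*n)\ge\int_0^t\!\!\int w\cdot\nabla\Phi-C,\qquad \Phi(x):=\int\big[h(x-y)-h(y)\big]\nu(y)\,dy. \tag{7.4}
$$
This $\Phi$ does not depend on $t'$. It satisfies $\Phi(0)=0$ and $|\nabla\Phi|+|\nabla^2\Phi|\le C$.

We next show that $\Phi$ is bounded below. Peetre's inequality $\langle x+y\rangle\le\sqrt2\langle x\rangle\langle y\rangle$ gives
$$
h(x-y)-h(y)\ge-h(x)-1\ \text{ for all }y,\qquad h(x-y)-h(y)\ge h(x)-C\ \text{ for }|y|\le5 .
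$$
The total mass of $\nu$ is $2M$. By (7.2), at least $\eta+(M-\eta)=M$ of it lies in $B(0,5)$. Since $h\ge0$, we get $\Phi\ge-C$. So there is $s_0=s_0(M)>0$ such that $\Phi\ge-s_0$ everywhere and $\Phi+1\le s_0$ on $\overline{B(0,1)}$.

Choose $\chi_k\in C^1_c(\mathbb R)$ with $0\le\chi_k\le1$ and $|\chi_k'|\le1$, equal to $1$ on $[-s_0,k]$ and to $0$ on $(-\infty,-s_0-2]$. Let $X_k(\sigma)=\int_{-\infty}^\sigma\chi_k$. Then $\nabla[X_k(\Phi)]\to\nabla\Phi$ pointwise and boundedly. Hence
$$
\int_0^t\!\!\int w\cdot\nabla\Phi=\lim_{k\to\infty}\int(n(t)-n_0)X_k(\Phi). \tag{7.5}
$$

Define $\tau$ and $Z$ as in Proposition 6.2, using this $\Phi$ and $\chi=\chi_k$. Since $|X_k(\Phi)-X_k(\Phi_\omega)|\le1$, the layer-cake formula gives
$$
\int(n(t)-n_0)X_k(\Phi)\ge\mathbb E\int\chi_k(s)\big[\tau_t(s)-\tau_0(s)\big]ds-2M .
$$
We compare $\tau$ with $\Theta(\tau)$ using (7.1).

* For all $s$, we have $\tau_t(s)\ge\Theta(\tau_t(s))$.
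* For $s\ge s_0$, the set $\{\Phi_\omega>s\}$ lies outside $B(0,1)$. So $\tau_0(s)\le\eta$ and $\tau_0(s)=\Theta(\tau_0(s))$.
* The rest of the support of $\chi_k$ lies in $[-s_0-2,s_0]$, and there $\tau_0-\Theta(\tau_0)\le C$.

Therefore, by Proposition 6.2,
$$
\int(n(t)-n_0)X_k(\Phi)\ge Z(t)-Z(0)-C\ge-CY(t)-C\ge-C,
$$
uniformly in $k$. With (7.4) and (7.5), this proves (7.3).

*Step 3: closing the estimate.* Put
$$
p=1+D_1+\|\nabla u\|_2^2,\qquad y(t)=\int_0^tp .
$$
Integrate (4.1) with $R=1$, and use (7.3) and $t\le1$. This gives $E_1(t)+y(t)\le E_1(0)+C$ on $I$. By (3.5) and (4.3), we have $F_1[n(t)]\ge-\frac\kappa2\log p(t)-C$. Hence
$$
y+\tfrac12\|u\|_2^2\le E_1(0)+\frac\kappa2\log p+C\qquad\text{on }I .
$$
Since $E_1(0)\le0$, this has two consequences:
$$
\|u\|_2^2\le Cp,\qquad p^{-1/4}\le Ce^{(E_1(0)-y)/(2\kappa)} .
$$
Thus for $t\in I$,
$$
Y(t)\le C\int_0^tp^{3/4}=C\int_0^tp^{-1/4}y'\le Ce^{E_1(0)/(2\kappa)}\int_0^\infty e^{-\sigma/(2\kappa)}d\sigma=C_1e^{E_1(0)/(2\kappa)},
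$$
with $C_1=C_1(M)$.

Take $c_*=c_0/(2C_1)$. Then $Y\le c_0\delta/2$ on $I$. Since $Y$ is continuous on $[0,T^*)$, it follows that $I=[0,T^*)$. As $I\subset[0,1]$, we conclude that $T^*\le1$. ∎

**Proof of Theorem 1 for $M>8\pi$.** After a shift of the initial time, the solution is smooth. If $n_0\log(1+|x|)\in L^1$, then (1.3) holds because $n_0$ is bounded, and Theorem 2 gives $T^*<\infty$.

Otherwise there is a sequence $L\to\infty$ along which
$$
\delta_L:=\int_{|x|>5L}n_0\ge L^{-1/4}.
$$
Indeed, the opposite inequality for all large $L$ would make the logarithmic moment finite.

Since $n_0$ is bounded, $\int n_0\log^+(L^2n_0)\le2M\log L+O(1)$. By Fatou's lemma,
$$
\iint n_0(x)n_0(y)\log^+\frac L{|x-y|}\ge(M^2-o(1))\log L .
$$
Therefore $E_L[n_0,u_0]\le-(\kappa-o(1))\log L\le-\frac34\kappa\log L$ for large $L$.

Consider the rescaled solution (2.1), for $L$ in the sequence above. Its initial mass outside $B(0,1)$ tends to $0$. Its initial mass outside $B(0,5)$ is $\delta_L$. For large $L$ its initial energy satisfies $E_1(0)\le0$ and
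$$
e^{E_1(0)/(2\kappa)}\le L^{-3/8}\le c_*L^{-1/4}\le c_*\delta_L .
$$
Proposition 7.1 applies and gives $T^*\le L^2<\infty$. The assertion about the entropy is Lemma 2.1. ∎

## 8. The case $M\le8\pi$

This half of Theorem 1 follows from [WWZ] and (L3). Here is a proof from the lemmas above.

Suppose that $M\le8\pi$ and $T^*<\infty$. After a shift of time, the solution is smooth and $n_0>0$ everywhere. Put
$$
q(x,t)=8\pi-m(x,1)\ge0,\qquad S=\int q\,n\log^+n,\qquad H=E_1+M+1 .
$$
By (3.6), $H\ge1+\frac12\|u\|_2^2+\frac1{8\pi}S$.

Let $\zeta=\nabla\ell_1*n$, a bounded Lipschitz field. Since $\nabla\ell_1$ vanishes on $B(0,1)$ and $|\nabla\ell_1|\le1$, we have $|\zeta|\le q$. Since $\Delta\ell_1$ is arc length on the unit circle, $\|\operatorname{div}\zeta\|_1=2\pi M$. So (4.2) gives $|\int j\cdot\zeta|\le C(1+\sqrt{D_1})$.

By (2.3), (2.2) and the bound $G(z)\le C(1+\log^+(1/|z|))$,
$$
\Big|\int nu\cdot\zeta\Big|\le\int qn|u|\le C\|u\|_{H^1}(1+S)^{1/2}.
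$$
Now (4.1) and Young's inequality give $H'\le CH$. Hence $S$ is bounded on $[0,T^*)$.

It remains to bound $q$ from below. If $\gamma$ is smooth, convex and vanishes near $0$, then
$$
\frac d{dt}\int\gamma(n)=-\int\gamma''(n)|\nabla n|^2+\int n\big(n\gamma'(n)-\gamma(n)\big).
$$
Approximating $(s-\lambda)_+$ by such functions gives $\int(n(t)-\lambda)_+\le\int(n_0-\lambda)_++\lambda Mt$ for every $\lambda>0$. Hence
$$
q(x,t)\ge\int\min(n(t),\lambda)-\pi\lambda\ge\lambda\Big(\int\min(n_0/\lambda,1)-MT^*-\pi\Big).
$$
Since $n_0>0$ everywhere, the last integral tends to $\infty$ as $\lambda\to0$. So $q\ge\lambda$ on $\mathbb R^2\times[0,T^*)$ for some $\lambda>0$. Then $\int n\log^+n$ is bounded, which contradicts Lemma 2.1. This completes the proof of Theorem 1. ∎
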